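\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,dsfont}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\wt}{\widetilde}
\newcommand{\1}{{\mathds 1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bp}{\noindent {\it Proof}.\,\,}
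\newcommand{\ep}{\hfill$\Box$ \vskip 0.08in}

\begin{document}

\title[Perturbations of the elliptic measure in non-divergence form]{The perturbation theory of the elliptic measure fails in non-divergence form, except in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In $\R^n_+$, we determine whether the perturbation theorem of Fefferman, Kenig, and Pipher holds for general uniformly elliptic operators $L=\sum a_{ij}\partial_{ij}$. It holds if $n=2$. It fails if $n\geq 3$, however small the perturbation: given any two doubling measures on the boundary and any smooth function $0<\varepsilon\leq 1$, we construct $L$, with coefficients smooth in the open half-space, such that the elliptic measure of $L$ is comparable to the first measure and that of $L+\varepsilon\Delta$ to the second. When $n\geq 4$, we also show that a bound on the transversal derivative of the coefficients gives no $A_\infty$ estimate.
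\end{abstract}

\maketitle

\noindent{\bf Key words:} elliptic measure, non-divergence form, Carleson perturbation, Green function with pole at infinity, $A_\infty$-absolute continuity.

\tableofcontents

\section{Introduction}

\subsection{History and motivation}

Let $n=d+1\geq2$ and $\R^n_+=\{(x,t)\in\R^d\times(0,+\infty)\}$. The elliptic measure of a uniformly elliptic operator $-\diver\A\nabla$ on $\R^n_+$ may be singular (\cite{CFK}, \cite{MM}). A central problem is thus to find the largest classes of coefficients for which this measure is $A_\infty$, or equivalently for which the $L^p$ Dirichlet problem is solvable for some $p<\infty$.

Most positive results are obtained in two stages. One first treats a model with some symmetry: the Laplacian on a Lipschitz domain in \cite{Da1}, $t$-independent coefficients in \cite{JK} and \cite{HKMP}, or $x$-independent coefficients in \cite{Fen}, where Feneuil estimates the Green function with pole at infinity and reads the elliptic measure from it. One then perturbs the model. Say that $\A_1$ is a {\bf Carleson perturbation} of $\A_0$ if
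\begin{equation}\label{CP}
\sup_{x\in\R^d,\,r>0}\ \fint_{B_{\R^d}(x,r)}\int_0^r \sup_{|Z-(y,t)|<t/4}|\A_1(Z)-\A_0(Z)|^2\,\frac{dt\,dy}{t}\leq K<\infty .
\end{equation}
Following \cite{FJK} and \cite{Da2}, Fefferman, Kenig, and Pipher proved in \cite{FKP} that \eqref{CP} preserves the $A_\infty$ property. Their theorem requires no regularity of $\A_0$ or $\A_1$, which explains its wide use. It has been extended to rough domains and to boundaries of any codimension, see for instance \cite{MP} and \cite{FP}.

This article concerns the operators in non-divergence form
\[ L_\A u=\A:D^2u=\sum_{i,j}\A_{ij}\,\partial_{ij}u. \]
Their basic theory is parallel to the one in divergence form. The Harnack inequality, the comparison principle, and the doubling of the elliptic measure hold with constants that depend only on ellipticity (\cite{Ba}, \cite{FGMS}), and the elliptic measure can again be singular (\cite{MMS}). The perturbation theory, on the other hand, is known only under a regularity assumption. Rios proved in \cite{Ri} the analogue of \cite{FKP} for coefficients with a small BMO modulus. Under the same kind of assumption, Dindo\v{s} and Wall showed in \cite{DW} that a small $K$ preserves the exponent $p$.

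Can the BMO assumption be removed? For merely measurable coefficients and $n\geq3$, solutions need not be unique, by the examples of Nadirashvili \cite{Na} and Safonov \cite{Sa}. This does not answer the question. As in the basic theory, one can take coefficients that are smooth inside the domain, so that the elliptic measure is well defined, and make no quantitative use of the smoothness. We shall see that the answer is then yes in the plane and no in every higher dimension. In the latter case, \eqref{CP} cannot be replaced by any bound $|\A_1-\A_0|\leq\varepsilon(X)$ with a continuous function $\varepsilon>0$.

\subsection{Presentation of the results}

In the sequel, $\Omega$ is either $\R^n_+$ or a bounded Lipschitz domain. A symmetric matrix is $\Lambda$-elliptic if its eigenvalues lie in $[\Lambda^{-1},\Lambda]$. We write $\E(\Lambda)$ for the set of matrix-valued functions $\A\in C^\infty(\Omega)$ that are $\Lambda$-elliptic at each point. If $\A\in\E(\Lambda)$ and $f$ is bounded and continuous on $\partial\Omega$, there is a unique bounded solution $u_f\in C^\infty(\Omega)\cap C(\overline\Omega)$ to $L_\A u=0$ with boundary values $f$. The elliptic measure is the probability measure given by
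\[ u_f(X)=\int_{\partial\Omega}f\,d\omega_\A^X. \]

Let $\Omega=\R^n_+$. To a cube $Q\subset\R^d$ with center $x_Q$ and side $\ell(Q)$, we associate $X_Q=(x_Q,\ell(Q))$. We write $\omega_\A\in A_\infty$ if for each $\sigma>0$ there is $\delta>0$ such that, for all cubes $Q$ and Borel sets $E\subset Q$,
\begin{equation}\label{Ainfty}
\omega_\A^{X_Q}(E)<\delta\quad\text{implies}\quad|E|<\sigma|Q|.
\end{equation}
If $\mu$ is a measure on $\R^d$, we write $\omega_\A\simeq\mu$ if, for the same $Q$ and $E$,
\begin{equation}\label{simeq}
C^{-1}\frac{\mu(E)}{\mu(Q)}\leq\omega_\A^{X_Q}(E)\leq C\frac{\mu(E)}{\mu(Q)}.
\end{equation}
Every $\A\in\E(\Lambda)$ satisfies \eqref{simeq} for some doubling measure $\mu$, its elliptic measure with pole at infinity. Our main result says that these measures can be prescribed independently for two operators that are as close as we wish.

\begin{theorem}\label{Main1}
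Let $n\geq3$ and $\Omega=\R^n_+$. Let $\mu_0$ and $\mu_1$ be non-zero doubling measures on $\R^{d}$, and let $\varepsilon:\Omega\to(0,1]$ be any smooth function. Then there exists $\A\in\E(\Lambda)$ such that
\[ \omega_\A\simeq\mu_0\qquad\text{and}\qquad\omega_{\A+\varepsilon I}\simeq\mu_1. \]
The constant $\Lambda$ and the constants in \eqref{simeq} depend only on $n$ and the doubling constants. In particular, they do not depend on $\varepsilon$.
\end{theorem}

It will follow from a statement about arbitrary pairs of operators. Let $\dd(\A,\B)\in[0,+\infty]$ be the smallest $\delta$ such that
\[ e^{-\delta}\omega_\B^X\leq\omega_\A^X\leq e^\delta\omega_\B^X\qquad\text{for all }X\in\Omega. \]

\begin{theorem}\label{Main2}
Let $n\geq3$ and $\Lambda\geq1$. There exists $\wt\Lambda=\wt\Lambda(n,\Lambda)$ with the following property. For all $\B_0,\B_1\in\E(\Lambda)$, all smooth $\varepsilon:\Omega\to(0,1]$, and all $\delta>0$, there is $\A\in\E(\wt\Lambda)$ such that
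\[ \dd(\A,\B_0)\leq\delta\qquad\text{and}\qquad\dd(\A+\varepsilon I,\B_1)\leq\delta. \]
\end{theorem}

\noindent{\em Remarks:}
\begin{enumerate}[(i)]
\item In Theorem \ref{Main1}, take $\mu_0=dx$, a singular doubling measure $\mu_1$ (see \cite{BA}), and $\varepsilon=c\,e^{-t-1/t}$. Then $L=L_\A$ has a Poisson kernel bounded above and below in the sense of \eqref{simeq}, while the elliptic measure of $L+\varepsilon\Delta$ is singular. Yet the perturbation is smooth up to the boundary, vanishes there to infinite order, and satisfies \eqref{CP} with $K$ as small as we like. So the BMO assumption cannot be removed from \cite{Ri} or \cite{DW}.

\item Taking $\varepsilon$ constant in Theorem \ref{Main2}, we see that for $n\geq3$ and a fixed large $\wt\Lambda$, the solution of the Dirichlet problem is not a uniformly continuous function of $\A\in\E(\wt\Lambda)$ for the $L^\infty$ norm.
\end{enumerate}

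The restriction on the dimension is necessary.

\begin{theorem}\label{Main3}
Let $\Omega=\R^2_+$, and let $\A_0,\A_1\in\E(\Lambda)$ satisfy \eqref{CP}. If $\omega_{\A_0}\in A_\infty$, then $\omega_{\A_1}\in A_\infty$, with constants that depend only on $\Lambda$, $K$, and the $A_\infty$ constants of $\omega_{\A_0}$.
\end{theorem}

The last result concerns transversal regularity. In divergence form, a bound on $\partial_t\A$ gives an $A_\infty$ estimate at unit scale, whatever the dependence on $x$, by \cite{JK} and \cite{FKP}. This fails as well.

\begin{theorem}\label{Main4}
Let $n\geq4$ and $\Omega=\R^n_+$. There exist $\Lambda\geq1$, $c>0$, and a cube $Q_0$ such that, for every $\delta>0$, one can find a $\Lambda$-elliptic $\A\in C^\infty(\R^n)$ and a Borel set $E\subset Q_0$ with
\[ \|\partial_t\A\|_\infty\leq\delta,\qquad|E|\leq\delta,\qquad\omega_\A^{X_{Q_0}}(E)\geq c. \]
\end{theorem}

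The counterexamples come from the following mechanism. Stack thin layers, orthogonal to $e_3$, of two diagonal operators $\sum a_j\partial_{jj}$. In the limit, the ratios $a_j/a_3$ are averaged. If $a_2$ is tiny in the first material and $a_1$ is tiny in the second, then the effective $a_1/a_3$ depends almost only on the first material, and the effective $a_2/a_3$ on the second. Relative errors $+\sigma$ and $-\sigma$ in the two materials thus create an error close to $2\sigma$ in $a_1/a_2$. We show that this amplification can be repeated indefinitely with bounded ellipticity.

The idea of iterating a homogenization in three variables is due to \cite{Na} and \cite{Sa}, whose non-uniqueness theorems compare coefficients with the same limit almost everywhere. See also \cite{LST} for a recent three-dimensional counterexample to $W^{1,1}$ estimates. What we add is an exact scheme that reaches every pair of operators from coefficients with a prescribed, uniformly small, difference, together with a control of the elliptic measures at all scales. In the proof of Theorem \ref{Main3}, the use of the Green function as a weight follows \cite{Fen} and \cite{FP}.

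Section \ref{S2} collects known estimates. In Section \ref{S3}, we prescribe the elliptic measure of a single operator through its Green function with pole at infinity. Section \ref{S4} contains the amplification scheme. The theorems are proved in Sections \ref{S5} to \ref{S7}. We write $a\lesssim b$ for $a\leq Cb$, and $a\approx b$ when $a\lesssim b\lesssim a$. The norm of a matrix is its operator norm.

\section{General results on the elliptic measure}\label{S2}

\begin{proposition}\label{basic}
Let $\A\in\E(\Lambda)$. The following hold with constants that depend only on $n$, $\Lambda$, and $\Omega$.
\begin{enumerate}[\em (a)]
\item Solutions are locally H\"older continuous, and non-negative solutions satisfy the Harnack inequality.
\item If $\xi\in\partial\Omega$ and $u$ is a solution in $\Omega\cap B(\xi,r)$, continuous up to $\partial\Omega$, then
\[ |u(X)-u(\xi)|\lesssim\Big(\frac{|X-\xi|}{r}\Big)^\alpha\sup|u|+\osc_{\partial\Omega\cap B(\xi,r)}u. \]
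\end{enumerate}
If $\Omega=\R^n_+$, we also have:
\begin{enumerate}[\em (a)]
\addtocounter{enumi}{2}
\item A non-negative solution in $\Omega\cap B(\xi,2r)$ that vanishes continuously on $\partial\Omega\cap B(\xi,2r)$ is bounded on $\Omega\cap B(\xi,r)$ by $Cu(\xi+re_n)$.
\item $\omega_\A^{X_Q}(Q)\gtrsim1$, and $\omega_\A^X(E)\approx\omega_\A^X(Q)\,\omega_\A^{X_Q}(E)$ if $E\subset Q$ and $\dist(X,Q)\geq\ell(Q)$.
\end{enumerate}
\end{proposition}

Items (a) and (b) are the Krylov--Safonov estimates, see \cite[\S\S 9.8--9.9]{GT}. Items (c) and (d) are the Carleson estimate and the change of pole formula, see \cite{Ba} and \cite{FGMS}. By (d) and the theory of weights, \eqref{Ainfty} is equivalent to the existence of $q>1$ such that, for all $Q$, $\omega_\A^{X_Q}$ has a density $k_Q$ on $Q$ with
\begin{equation}\label{RH}
\Big(\fint_Qk_Q^q\Big)^{1/q}\lesssim|Q|^{-1}.
\end{equation}

When $\Omega=\R^n_+$, set $B_R^+=\Omega\cap B(0,R)$, and let $h_R$ be the solution in $B_R^+$ with boundary values $(2|X|/R-1)_+$. By (b),
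\begin{equation}\label{hR}
0\leq h_R(X)\lesssim(|X|/R)^\alpha.
\end{equation}
Comparison with $h_R$ shows that bounded subsolutions satisfy the maximum principle in every open subset of $\Omega$.

\begin{lemma}\label{ABP}
\begin{enumerate}[\em (i)]
\item Let $\A\in\E(\Lambda)$ and let $O\subset\Omega$ be open. Assume that $v\in C^2(O)\cap C(\overline O)$ is bounded and vanishes on $\partial O$, and that $L_\A v=0$ outside a ball of radius $r$ centered on $\partial\Omega$ (which contains $\Omega$ if $\Omega$ is bounded). Then $\|v\|_\infty\lesssim r\|L_\A v\|_{L^n(O)}$.
\item Let $\A_k,\A\in\E(\Lambda)$. Assume that on each compact subset of $\Omega$ we have $\A_k=\A$ for large $k$. Then $\omega^X_{\A_k}\to\omega^X_\A$ weakly for each $X$.
\end{enumerate}
\end{lemma}

\bp If $\Omega$ is bounded, (i) is the Alexandrov--Bakelman--Pucci estimate \cite[Theorem 9.1]{GT}. Otherwise, take the ball centered at $0$. By the maximum principle, $\|v\|_\infty$ is the supremum of $|v|$ on $O\cap B_r^+$. The same estimate on $O\cap B^+_{Nr}$ gives $|v|\leq\|v\|_\infty h_{Nr}+CNr\|L_\A v\|_{L^n}$, and we choose $N$ so that $h_{Nr}\leq1/2$ on $B_r^+$.

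In (ii), the solutions with a given boundary datum are equicontinuous on compact subsets of $\overline\Omega$, by (a) and (b). Any limit point is the unique bounded solution for $\A$. \ep

\section{Prescribed Green functions with pole at infinity}\label{S3}

In \cite{Fen}, the operator is given and the Green function with pole at infinity is computed. Here we choose the Green function first. The averaging below is in the spirit of \cite{BA} and \cite{KMW}.

\begin{proposition}\label{prescribe}
Let $n\geq2$, $\Omega=\R^n_+$, and let $\mu$ be a non-zero doubling measure on $\R^d$. There exists $\B\in\E(\Lambda)$ such that $\omega_\B\simeq\mu$. All the constants depend only on $n$ and the doubling constant.
\end{proposition}

\bp {\bf Step 1: The operator.} Fix a non-negative $\rho\in C_0^\infty(B_{\R^d}(0,2))$ with integral $1$ and $\rho\gtrsim1$ on the unit ball. For $v\in\R^d$, write $\hat v=(v,1)\in\R^n$. With $v=(x-y)/t$, set
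\[ k(x,t)=t^{-d}\int\rho(v)\,d\mu(y),\qquad\B(x,t)=\frac{t^{-d}}{k(x,t)}\int\rho(v)\,\hat v\otimes\hat v\,d\mu(y). \]
Both are smooth, $k(x,t)\approx t^{-d}\mu(B_{\R^d}(x,t))$, and $\B$ is bounded. If $\xi\in\R^n$ is a unit vector, then $|\xi\cdot\hat v|\geq c$ for all $v$ in some ball of radius $c=c(n)$ contained in the unit ball. Since $\mu$ is doubling, $\B\xi\cdot\xi\gtrsim1$. So $\B\in\E(\Lambda)$.

Let $\varphi\in C^2(\Omega)\cap C(\overline\Omega)$ have bounded support, and set
\[ H(t)=\int\varphi(x,t)k(x,t)\,dx=\iint\varphi(y+tv,t)\rho(v)\,dv\,d\mu(y). \]
The second expression shows that $H(0^+)=\int\varphi(y,0)\,d\mu(y)$ and that $H''(t)=\int k\,L_\B\varphi\,dx$. Since $H$ vanishes for large $t$,
\begin{equation}\label{Gid}
H(\tau)=\iint_{t>\tau}(t-\tau)\,k\,L_\B\varphi\,dx\,dt\qquad\text{for }\tau>0.
\end{equation}
In the limit $\tau\to0$, this says that $G=tk$ is a Green function with pole at infinity for the adjoint operator, with boundary measure $\mu$.

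\medskip

\noindent{\bf Step 2: The upper bound in \eqref{simeq}.} Let $f\geq0$ be continuous and compactly supported. For large $R$, let $u_R$ be the solution in $B_R^+$ equal to $f$ on the flat part of the boundary and to $0$ on the rest. Let $\Theta$ be smooth and convex on $[0,\infty)$, zero near $0$, with $0\leq\Theta(s)\leq s$. The function $\varphi=\Theta(u_R)$, extended by $0$, is admissible in \eqref{Gid}, and $L_\B\varphi\geq0$. Hence $H(t)\leq H(0^+)\leq\int f\,d\mu$. Letting $\Theta(s)\to s$ and $R\to\infty$, we get
\[ \int u_f(x,t)k(x,t)\,dx\leq\int f\,d\mu. \]
For $t=\ell(Q)$, the Harnack inequality gives $u_f(X_Q)\mu(Q)\lesssim\int f\,d\mu$.

\medskip

\noindent{\bf Step 3: The lower bound.} By scaling and translation, assume that $x_Q=0$ and that $Q$ has diameter $1$. Let $f\geq0$ be continuous and supported in $B_{\R^d}(0,1)$, normalized so that $u=u_f$ satisfies $u(X_Q)=1$. Take $\Psi\in C_0^\infty(B(0,4))$ equal to $1$ on $B(0,3)$, and a non-negative $\zeta\in C_0^\infty(\{2<|X|<5\})$ equal to $1$ on $\{3\leq|X|\leq4\}$. By Proposition \ref{basic} (a) and (c), $u\lesssim1$ on the support of $\zeta$. The function $\varphi=\Psi u-\zeta^2u^2$ has boundary values $f$, and
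\[ L_\B\varphi\leq C+C\zeta|\nabla u|-c\,\zeta^2|\nabla u|^2\leq C. \]
So \eqref{Gid} yields $\int f\,d\mu\lesssim\iint_{B_5^+}tk\lesssim\mu(Q)$, as desired. \ep

\section{Splittings of pairs of matrices}\label{S4}

This section is purely algebraic. A {\bf pair} is a couple $(\B_0,\B_1)$ of positive definite symmetric matrices. Since an equation is unchanged by a scalar factor, we identify $(\B_0,\B_1)$ with $(c_0\B_0,c_1\B_1)$ for all $c_0,c_1>0$.

\begin{definition}\label{defsplit}
A pair $(\B_0,\B_1)$ {\bf splits} into the pairs $(\B_0',\B_1')$ and $(\B_0'',\B_1'')$, with direction $\xi\in\R^n\setminus\{0\}$ and proportion $\theta\in(0,1)$, if suitable representatives satisfy
\[ \B_m=\B_m'+\B_m''\quad\text{and}\quad\B_m'\xi\cdot\xi=\theta\,\B_m\xi\cdot\xi\qquad\text{for }m=0,1. \]
A pair {\bf decomposes} into a family of pairs if it is reduced to this family by finitely many successive splittings.
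\end{definition}

We shall see in Lemma \ref{layers} that a splitting is realized by thin layers orthogonal to $\xi$, and that the same layers serve for $m=0$ and $m=1$. For $z\in\R^n$, write $e^z=\diag(e^{z_1},\dots,e^{z_n})$. The next lemma is the heart of the article.

\begin{lemma}\label{cycle}
Let $n\geq3$, $R>0$, and $Z=[-R,R]^n$. For $z\in Z$, the pair $(I,e^z)$ decomposes into pairs of the following two types:
\begin{itemize}
\item $(F,F)$, where $F$ is diagonal and independent of $z$;
\item $(I,e^{\Phi(z)})$, where $\Phi:Z\to Z$ is smooth, $\Phi(0)=0$, and $\Phi$ is $\frac34$-Lipschitz for the sup norm.
\end{itemize}
The tree of splittings, its proportions, and its directions depend only on $n$ and $R$. The directions are coordinate vectors, and all the matrices involved are diagonal and smooth in $z$.
\end{lemma}

\bp {\bf Step 1: The basic move.} For $b\in(0,\infty)^n$ and $w\in\R^n$, let $[b,w]$ be the pair $(\diag(b_j),\diag(b_je^{w_j}))$. It is unchanged if we multiply $b$ by a positive scalar, or add to $w$ a multiple of $\mathbf 1=(1,\dots,1)$. Choose $\eta\in(0,1)$ so small that
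\[ \phi(s)=\log\frac{e^s-\eta}{1-\eta} \]
is defined on $[-2R,2R]$ and satisfies $1\leq\phi'\leq(3/2)^{1/(2n)}$ there. Note that $\phi(0)=0$.

Take an index $i$, a set $J$ of indices different from $i$, $\theta\in(0,1)$, and $w\in[-2R,2R]^n$. Since $(1-\eta)e^{\phi(s)}+\eta=e^s$, the pair $[b,w]$ splits, with direction $e_i$ and proportion $\theta$, into the pairs $[b',w']$ and $[b'',w'']$ given by
\[
\begin{array}{c|c|c}
 & (b'_j,w'_j) & (b''_j,w''_j)\\ \hline
j=i & (\theta b_j,\ w_j) & ((1-\theta)b_j,\ w_j)\\
j\in J & ((1-\eta)b_j,\ \phi(w_j)) & (\eta b_j,\ 0)\\
j\notin J\cup\{i\} & (\eta b_j,\ 0) & ((1-\eta)b_j,\ \phi(w_j))
\end{array}
\]
We call this splitting $M(i,J,\theta)$. The vectors $b'$ and $b''$ do not depend on $w$.

\medskip

\noindent{\bf Step 2: Separation of the coordinates.} Apply $M(1,\{2\},\frac12)$ to $[\mathbf 1,z]$. The first pair has $w'_3=0$ and the second has $w''_2=0$. This is where $n\geq3$ is used.

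Take either of these pairs, and let $i\in\{2,3\}$ be its vanishing coordinate. For each $j\neq i$ in turn, apply $M(i,\{j\},\frac12)$, set the first pair aside, and continue with the second. The pair set aside has the form $[b,se_j]$, where $s$ is either $0$ or the image of $z_j$ by at most $n$ iterations of $\phi$. The pair that remains at the end has $w=0$, so it is of the first type.

\medskip

\noindent{\bf Step 3: Return to the identity.} Consider a pair $[b,se_j]$ from Step 2. Choose $\theta_1,\dots,\theta_n\in(0,1)$ such that $\theta_ib_i$ is independent of $i$. For $i=1,\dots,n$ in turn, add a multiple of $\mathbf 1$ to $w$ so that $w_i=0$, and apply $M(i,\{1,\dots,n\}\setminus\{i\},\theta_i)$.

Each time, the second pair has $w''=0$ and is of the first type. We continue with the first pair. It still has the form $[\,\cdot\,,se_j]$, with $s$ replaced by $\phi(s)$ if $i\neq j$, and by $-\phi(-s)$ if $i=j$. After the $n$ moves, each $b_i$ has been multiplied by $\theta_i(1-\eta)^{n-1}$, so all the entries of $b$ are equal.

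We are left with $[\mathbf 1,\psi(z_j)e_j]$, where $\psi$ is either $0$ or a composition of at most $2n$ maps $\phi$ or $-\phi(-\,\cdot\,)$. Therefore $\psi(0)=0$, $|\psi'|\leq3/2$ on $[-R,R]$, and all the vectors $w$ that we used lie in $[-2R,2R]^n$. Finally, this pair equals $(I,e^{\Phi(z)})$ with
\[ \Phi(z)=\psi(z_j)\big(e_j-\tfrac12\mathbf 1\big). \]
The vector $e_j-\frac12\mathbf 1$ has sup norm $\frac12$, so $\Phi$ is $\frac34$-Lipschitz. \ep

\begin{corollary}\label{close}
Let $n\geq3$ and $\Lambda\geq1$. There is $\kappa=\kappa(n,\Lambda)$ such that, for every $\sigma>0$, any pair of $\Lambda$-elliptic matrices decomposes into pairs $(F_0,F_1)$ for which
\begin{equation}\label{closepair}
(F_0)_{11}=(F_1)_{11}=1,\qquad F_0\text{ is $\kappa$-elliptic},\qquad|F_1-F_0|\leq\sigma.
\end{equation}
\end{corollary}

\bp Write $\B_0=TT^T$ and $\B_1=Te^zT^T$, where $|z_j|\leq R:=1+2\log\Lambda$. Apply Lemma \ref{cycle} to $(I,e^z)$, then to the resulting pairs of the second type, and so on. After $k$ rounds, we have pairs $(F,F)$, with $F$ in a finite set that depends only on $n$ and $R$, and pairs $(I,e^w)$ with $|w_j|\leq(3/4)^kR$. The map $\B\mapsto T\B T^T$ sends a splitting with direction $\xi$ to a splitting with direction $(T^T)^{-1}\xi$. Apply it, normalize the $(1,1)$ entries, and take $k$ large. \ep

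One more splitting turns a small difference into a prescribed one.

\begin{lemma}\label{last}
Given $\kappa\geq1$, set $\theta=1/(4\kappa)$. There is $\Lambda_1=\Lambda_1(\kappa)$ such that the following holds. If $0<\varepsilon\leq1$ and $(F_0,F_1)$ satisfies \eqref{closepair} with $\sigma\leq\theta\varepsilon/16$, then $(F_0,F_1)$ splits, with direction $e_1$ and proportion $\theta$, into
\[ (\A',\A'+\varepsilon I)\qquad\text{and}\qquad(\A'',\A''+\varepsilon I), \]
where $\A'$ and $\A''$ are $\Lambda_1$-elliptic and depend smoothly on $\varepsilon$.
\end{lemma}

\bp Set $\tau=\theta/(8\kappa)$ and
\[ H=\frac1{1-\tau}\Big(\frac2\varepsilon(F_0-F_1)-\tau(F_0-I)\Big). \]
Then $H_{11}=0$ and $|H|\leq\theta/2$. Define
\begin{align*}
F_0'&=\theta I+H, & F_1'&=\Big(1-\frac\varepsilon2\Big)F_0'+\frac\varepsilon2\,\theta I,\\
F_0''&=F_0-F_0', & F_1''&=\Big(1-\frac{\tau\varepsilon}2\Big)F_0''+\frac{\tau\varepsilon}2(1-\theta)I.
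\end{align*}
The eigenvalues of $F_0'$ lie in $[\theta/2,3\theta/2]$, and those of $F_0''$ in $[1/(2\kappa),\kappa]$. We have $(F_0')_{11}=(F_1')_{11}=\theta$ and
\[ F_1'+F_1''=F_0-\frac\varepsilon2\big((1-\tau)H+\tau(F_0-I)\big)=F_1. \]
So this is a splitting. The matrices
\[ \A'=\frac{2-\varepsilon}{\theta}F_0'\qquad\text{and}\qquad\A''=\frac{2/\tau-\varepsilon}{1-\theta}F_0'' \]
are as required, because $\A'+\varepsilon I$ and $\A''+\varepsilon I$ are positive multiples of $F_1'$ and $F_1''$. \ep

\section{Proof of Theorems \ref{Main1} and \ref{Main2}}\label{S5}

For a measurable field $\C$ of positive definite matrices, set
\[ \Res_\C u=\frac{\C:D^2u}{\tr\C}. \]
This quantity is unchanged when $\C$ is multiplied by a positive function, and $|\Res_\C u|\leq|D^2u|$. In particular, if $U$ is bounded and $u\in C^2(\overline U)$, then
\begin{equation}\label{open}
\C_k\to\C\text{ a.e.\ in }U\quad\text{implies}\quad\Res_{\C_k}u\to\Res_\C u\text{ in }L^n(U).
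\end{equation}

The first lemma is the classical homogenization of a layered medium, written with perturbed test functions as in \cite{Ev}.

\begin{lemma}\label{layers}
Let $O\subset U$ be bounded open sets. Let $\C'$ and $\C''$ be smooth and positive definite on $\overline U$, with $\C'\xi\cdot\xi=\theta(\C'+\C'')\xi\cdot\xi$ for some constant $\xi\neq0$ and $\theta\in(0,1)$. Let $\C$ be a measurable positive definite field on $U$, equal to $\C'+\C''$ on $O$. Define $\C_N$ as $\C$ on $U\setminus O$ and, for $X\in O$, as
\[ \C_N=\C'\ \text{ if }NX\cdot\xi\in(0,\theta)+\mathbb Z,\qquad\C_N=\C''\ \text{ if }NX\cdot\xi\in(\theta,1)+\mathbb Z. \]
Then for $u\in C^\infty(\overline U)$, $\sigma>0$, and all large enough $N$, there is $\varphi\in C_0^\infty(O)$ such that
\[ \|\varphi\|_\infty+\|\Res_{\C_N}(u+\varphi)-\Res_\C u\|_{L^n(U)}<\sigma. \]
\end{lemma}

\bp On $O$, set
\[ g=\frac{(\tr\C')\Res_\C u-\C':D^2u}{\C\xi\cdot\xi}=-\frac{(\tr\C'')\Res_\C u-\C'':D^2u}{\C\xi\cdot\xi}. \]
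Let $p\in C^{1,1}(\R)$ be $1$-periodic, with $p''=1/\theta$ on $(0,\theta)$ and $p''=-1/(1-\theta)$ on $(\theta,1)$. For $\zeta\in C_0^\infty(O)$ with $0\leq\zeta\leq1$, the function $\varphi=N^{-2}\zeta g\,p(NX\cdot\xi)$ satisfies
\[ D^2\varphi=\zeta g\,p''(NX\cdot\xi)\,\xi\otimes\xi+O_\zeta(1/N). \]
In both kinds of layers, it follows that
\[ \Res_{\C_N}(u+\varphi)-\Res_\C u=(1-\zeta)(\Res_{\C_N}u-\Res_\C u)+O_\zeta(1/N). \]
The first term is at most $2(1-\zeta)|D^2u|$. Choose $\zeta$ so that it is small in $L^n(O)$, and then take $N$ large. Finally, mollify $\varphi$; the mollifications converge uniformly and in $W^{2,n}$. \ep

The second lemma says that finitely many test functions control the elliptic measure at all scales.

\begin{lemma}\label{finite}
Let $\B\in\E(\Lambda)$, let $U\Subset\Omega$ be a non-empty open set, and let $\delta>0$. There exist $\eta>0$ and a finite family $\F$ of solutions to $L_\B v=0$ in $\Omega$ with the following property. Assume that $\A\in\E(\Lambda)$ equals $\B$ outside $U$, and that for each $v\in\F$ there is $\varphi\in C_0^\infty(U)$ such that
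\begin{equation}\label{test}
\|\varphi\|_\infty+\|\Res_\A(v+\varphi)\|_{L^n(U)}<\eta.
\end{equation}
Then $\dd(\A,\B)\leq\delta$.
\end{lemma}

\bp The positive solutions to $L_\B u=0$ in $\Omega$ with $\min_{\overline U}u=1$ form a precompact subset of $C^2(\overline U)$, by the Harnack inequality and the interior Schauder estimates. Let $\F$ be a finite $\eta$-net in this set.

Let $f\geq0$ be continuous, compactly supported, and not identically zero. Let $u$ and $\wt u$ be the solutions with datum $f$ for $\B$ and $\A$ respectively, and normalize $f$ so that $\min_{\overline U}u=1$. Pick $v\in\F$ with $\|u-v\|_{C^2(\overline U)}\leq\eta$, and let $\varphi$ be as in \eqref{test}. The function $w=\wt u-u-\varphi$ is bounded and vanishes on $\partial\Omega$. Moreover, $L_\A w=-L_\A(u+\varphi)$ vanishes outside $U$ and has $L^n$ norm at most $C\eta$. Here and below, $C$ depends only on $n$, $\Lambda$, $\Omega$, and $U$.

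By Lemma \ref{ABP} (i), $|\wt u-u|\leq C\eta\leq C\eta u$ on $\overline U$. In $\Omega\setminus\overline U$, both $u$ and $\wt u$ solve the same equation, so the maximum principle gives $|\wt u-u|\leq C\eta u$ in all of $\Omega$. It remains to choose $\eta$ small. \ep

\begin{proposition}\label{local}
Let $n\geq3$ and $\Lambda\geq1$. There is $\Lambda'=\Lambda'(n,\Lambda)\geq\Lambda$ such that the following holds. Let $S\subset U\Subset\Omega$, with $S$ compact and $U$ open. Let $\varepsilon:\Omega\to(0,1]$ be smooth and let $\delta>0$. Assume that $\B_0,\B_1\in\E(\Lambda')$ are $\Lambda$-elliptic on $U$. Then there are $\chi\in C_0^\infty(U)$, equal to $1$ on $S$, and a smooth $\A$ such that the matrices
\begin{equation}\label{glue}
\wt\B_m=\chi\,(\A+m\varepsilon I)+(1-\chi)\B_m,\qquad m=0,1,
\end{equation}
belong to $\E(\Lambda')$ and satisfy $\dd(\wt\B_m,\B_m)\leq\delta$.
\end{proposition}

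\bp {\bf Step 1: Good pairs.} Let $\kappa$, $\theta$, and $\Lambda_1$ be given by Corollary \ref{close} and Lemma \ref{last}, and set $\Lambda'=\max(\Lambda,\Lambda_1+1)$. Lemma \ref{finite}, applied to $\B_m$ in the class $\E(\Lambda')$, provides $\F_m$ and $\eta_m$. Call a couple $(\C_0,\C_1)$ of measurable positive definite fields on $U$ {\em good} if, for $m=0,1$ and each $v\in\F_m$, some $\varphi\in C_0^\infty(U)$ satisfies \eqref{test} with $\C_m$ and $\eta_m$ in place of $\A$ and $\eta$.

The couple $(\B_0,\B_1)$ is good, with $\varphi=0$. Multiplying $\C_0$ or $\C_1$ by a positive function does not affect goodness. Since the families are finite and \eqref{test} is strict, we have two further rules.
\begin{enumerate}[(1)]
\item By \eqref{open}, a sequence that converges a.e.\ to a good couple is eventually good.
\item Assume that, on an open set $O\subset U$, a good couple splits into two pairs that are smooth on $\overline U$, with constant direction and proportion. By Lemma \ref{layers}, applied to the functions $v+\varphi$ with one large $N$ for both values of $m$, the couple stays good when we replace it on $O$ by thin alternating layers of these two pairs.
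\end{enumerate}

\noindent{\bf Step 2: The construction.} Cut $U$ by a fine cubic grid, and freeze $(\B_0,\B_1)$ on each piece. By (1), we get a good couple which is constant and $\Lambda$-elliptic on each of finitely many disjoint open sets that cover almost all of $U$.

On each of these sets, take the decomposition of Corollary \ref{close} with $\sigma=\theta\min_{\overline U}\varepsilon/16$, and realize its splittings one after the other by (2). We get a good couple which is again constant on finitely many open sets, and whose values satisfy \eqref{closepair}.

On each of the new sets, realize by (2) the splitting of Lemma \ref{last} with $\varepsilon=\varepsilon(X)$. This is allowed because its direction and proportion do not depend on $\varepsilon$. The result is a good couple $(\A^\sharp,\A^\sharp+\varepsilon I)$, where $\A^\sharp$ is measurable and $\Lambda_1$-elliptic.

\medskip

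\noindent{\bf Step 3: Smoothing.} Extend $\A^\sharp$ by $I$ outside $U$, and let $\A_k$ be mollifications that converge to $\A^\sharp$ a.e. Let $\chi_k\in C_0^\infty(U)$ satisfy $0\leq\chi_k\leq1$, $\chi_k=1$ on $S$, and $\chi_k\to1$ in $U$. The matrices \eqref{glue} built from $\A_k$ and $\chi_k$ belong to $\E(\Lambda')$ and converge a.e.\ in $U$ to $\A^\sharp+m\varepsilon I$. By (1), they form a good couple for large $k$, and Lemma \ref{finite} applies. \ep

\noindent{\bf Proof of Theorem \ref{Main2}:} Set $\varrho(X)=|X|+1/\dist(X,\partial\Omega)$ and, for $k\geq1$,
\[ S_k=\{k-1\leq\varrho\leq k\},\qquad U_k=\{k-\tfrac32<\varrho<k+\tfrac12\}. \]
The compact sets $S_k$ cover $\Omega$. The sets $U_k\Subset\Omega$ are locally finite, and those whose indices have the same parity are disjoint.

Apply Proposition \ref{local} for $k=1,3,5,\dots$ successively, with $S_k$, $U_k$, and $2^{-k}\delta$. At each step, the current matrices are still $\Lambda$-elliptic on $U_k$. The sequence is eventually constant on each compact set, so it has a limit in $\E(\Lambda')\times\E(\Lambda')$. Starting from this limit, do the same for $k=2,4,\dots$, with $\Lambda'$ in the role of $\Lambda$. We obtain $\A_0,\A_1\in\E(\wt\Lambda)$, where $\wt\Lambda=\Lambda'(n,\Lambda'(n,\Lambda))$. By the triangle inequality and Lemma \ref{ABP} (ii), $\dd(\A_m,\B_m)\leq\sum_k2^{-k}\delta=\delta$.

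By \eqref{glue}, each step multiplies the defect $\B_1-\B_0-\varepsilon I$ by $1-\chi$, and step $k$ cancels it on $S_k$. Hence $\A_1=\A_0+\varepsilon I$ everywhere, and $\A=\A_0$ is the desired matrix. \ep

\noindent{\bf Proof of Theorem \ref{Main1}:} Proposition \ref{prescribe} gives $\B_0$ and $\B_1$ such that $\omega_{\B_m}\simeq\mu_m$. Apply Theorem \ref{Main2} to them with $\delta=1$. \ep

\section{Proof of Theorem \ref{Main3}}\label{S6}

Here $\Omega=\R^2_+$, and we write $L_m$ and $\omega_m$ for $L_{\A_m}$ and $\omega_{\A_m}$. The theorem is a consequence of the following bound on the relative entropy.

\begin{lemma}\label{entropy}
Under the assumptions of Theorem \ref{Main3}, let $Q$ be an interval, and let $f=\eta+f_0$, where $\eta>0$ and $f_0\geq0$ is continuous and compactly supported. Then
\begin{equation}\label{ent}
\int\log f\,d\omega_0^{X_Q}\leq\log\int f\,d\omega_1^{X_Q}+C,
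\end{equation}
where $C$ depends only on $\Lambda$, $K$, and the $A_\infty$ constants of $\omega_0$.
\end{lemma}

Indeed, by approximation, \eqref{ent} extends to $f=\eta+\1_E$. If $\omega_1^{X_Q}(E)\leq\eta<1$, we deduce that
\[ \omega_0^{X_Q}(E)\log(1/\eta)\leq\log2+C. \]
So \eqref{Ainfty} for $\omega_0$ implies \eqref{Ainfty} for $\omega_1$.

\medskip

\noindent{\it Proof of Lemma \ref{entropy}.} {\bf Step 1: The Green formula.} If $\chi\in C_0^\infty(\Omega)$ and $0\leq\chi\leq1$, replacing $\A_1$ by $\chi\A_1+(1-\chi)\A_0$ preserves the assumptions. By Lemma \ref{ABP} (ii), we may thus assume that $\A_1-\A_0$ is compactly supported in $\Omega$.

Let $u$ be the solution to $L_1u=0$ with datum $f$. Then $\log u$ is bounded, and $L_0\log u=p-q$, where
\[ p=\frac{(\A_0-\A_1):D^2u}{u},\qquad q=\frac{\A_0\nabla u\cdot\nabla u}{u^2}\geq0. \]
Exhaust $\Omega$ by smooth bounded domains. Their Green functions for $L_0$ increase to the Green function $G(X,Y)$ of $\Omega$, and we write $G=G(X_Q,\cdot)$. Apply the Green formula to $\log u$ in these domains, and pass to the limit, using \eqref{hR} for the boundary term. Since $p$ is compactly supported and $q\geq0$, we find that $\int Gq<\infty$ and
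\begin{equation}\label{green}
\int\log f\,d\omega_0^{X_Q}-\log u(X_Q)=\int_\Omega Gp-\int_\Omega Gq.
\end{equation}

\noindent{\bf Step 2: Estimates on a disc.} Let $D$ be a disc of radius $r$ with $500D\subset\Omega$, and write $G(D)=\int_DG$. By \cite[Theorem 2.2]{FS},
\begin{equation}\label{FSRH}
\Big(\fint_{D'}G^2\Big)^{1/2}\lesssim\fint_{D'}G\qquad\text{for all discs $D'$ with }4D'\subset\Omega.
\end{equation}
Hence $G$ is a Muckenhoupt weight on $4D$, with constants that depend only on $\Lambda$. In particular, for some $s=s(\Lambda)>0$,
\begin{equation}\label{Ap}
\Big(\fint_{4D}|\nabla u|^s\Big)^{1/s}\lesssim\Big(\frac1{G(4D)}\int_{4D}|\nabla u|^2G\Big)^{1/2}.
\end{equation}

We now use that $n=2$. The equation $L_1u=0$ forces the two eigenvalues of $D^2u$ to have opposite signs and comparable sizes, which gives Bernstein's inequality
\[ |D^2u|^2\lesssim-\det D^2u=\partial_t(u_xu_{xt})-\partial_x(u_xu_{tt}). \]
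Integrating against the square of a cut-off function, we get
\begin{equation}\label{bern}
\Big(\fint_D|D^2u|^2\Big)^{1/2}\lesssim\frac1r\Big(\fint_{2D}|\nabla u|^2\Big)^{1/2}.
\end{equation}
The same holds on any disc whose double lies in $\Omega$. By the Sobolev inequality, the $L^4$ average of $|\nabla u|$ on such a disc is controlled by its $L^2$ average on the double. An inequality of this kind remains true with any positive exponent on the right (\cite[Theorem 2]{IN}). Therefore the right-hand side of \eqref{bern} is at most $Cr^{-1}(\fint_{4D}|\nabla u|^s)^{1/s}$. With the Cauchy--Schwarz inequality, \eqref{FSRH}, \eqref{Ap}, and the Harnack inequality for $u$, we obtain
\begin{equation}\label{disc}
\int_DG\,\frac{|D^2u|}{u}\lesssim\Big(\frac{G(D)}{r^2}\Big)^{1/2}\Big(\int_{4D}Gq\Big)^{1/2}.
\end{equation}

\noindent{\bf Step 3: Absorption.} For a dyadic interval $S$, let $W_S=S\times[|S|/2,|S|)$ and $a_S=\sup_{W_S}|\A_1-\A_0|$. The assumption \eqref{CP} gives
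\begin{equation}\label{dyadic}
\sum_{S\subset P}a_S^2|S|\lesssim K|P|\qquad\text{for each dyadic interval }P.
\end{equation}
Cover $W_S$ by a bounded number of discs $D$ of radius $|S|/1000$ centered in $W_S$. As $S$ varies, the discs $4D$ have bounded overlap. Let $\chi_S$ be a smooth cut-off function, equal to $1$ on the discs that cover $W_S$ and supported within distance $|S|/10$ of $W_S$. Set
\[ g_S(X)=|S|^{-2}\int G(X,Y)\chi_S(Y)\,dY. \]
Summing \eqref{disc}, we get
\[ \int G|p|\lesssim\Big(\sum_Sa_S^2g_S(X_Q)\Big)^{1/2}\Big(\int Gq\Big)^{1/2}. \]
Hence the right-hand side of \eqref{green} is at most $C\sum_Sa_S^2g_S(X_Q)$.

\medskip

\noindent{\bf Step 4: Bound on the sum.} By Lemma \ref{ABP} (i) in the exhausting domains, $g_S\lesssim1$. The functions $t/|S|$ and $\omega_0^X(S)$ are positive solutions for $L_0$, and are bounded below on the support of $\chi_S$. The maximum principle, again in the exhausting domains, yields
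\begin{equation}\label{gS}
g_S(X_Q)\lesssim\min\Big(\frac{|Q|}{|S|},\ \omega_0^{X_Q}(S)\Big).
\end{equation}

Call $S$ large if $|S|>|Q|$ and $\dist(S,Q)\leq|S|$. There are boundedly many large intervals of each length, so their contribution is bounded, by the first estimate in \eqref{gS}.

Every other $S$ is contained in a maximal dyadic interval $P$ which is not large. These intervals $P$ are disjoint and satisfy $\dist(X_Q,P)\geq|P|$. By \eqref{gS} and Proposition \ref{basic} (d),
\[ \sum_{S\subset P}a_S^2g_S(X_Q)\lesssim\omega_0^{X_Q}(P)\int_P\Big(\sum_{S\subset P}a_S^2\1_S\Big)d\omega_0^{X_P}. \]
By \eqref{dyadic} and the John--Nirenberg inequality, the function in parentheses has bounded $L^m$ averages on $P$ for every $m<\infty$. By \eqref{RH} for $\omega_0$ and H\"older's inequality, the last integral is bounded. Since $\sum_P\omega_0^{X_Q}(P)\leq1$, the proof is complete. \ep

\section{Proof of Theorem \ref{Main4}}\label{S7}

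\noindent{\bf Step 1: A diagonal operator with a concentrated elliptic measure.} The operators of Section \ref{S3} are not diagonal, so we need another example, similar to those of \cite{MM} and \cite{MMS}. We again start from the Green function with pole at infinity. In this step $x\in\R$, and $\fint$ is the mean over $x\in[0,2\pi]$.

Let $\chi\in C_0^\infty(-1,1)$ be odd and equal to $\sinh$ near $0$. The functions $\chi_1(s)=\chi(s)/s$ and $\chi_2(s)=\chi''(s)/s$ are smooth and equal $1$ at $0$. Fix a small $a>0$ and an integer $J$, and let $N$ be a large integer. Set $k_0=1$, $k_j=\prod_{i=1}^j(1+a\cos N^ix)$, and
\[ V(x,t)=\sum_{j=1}^JN^{-3j}\,(k_j-k_{j-1})(x)\,\chi(N^jt). \]
Define $G=t-V_{xx}$ and $\beta=(t+V_{tt})/G$. As $N\to\infty$, uniformly,
\[ \frac Gt=1+\sum_j(k_j-k_{j-1})\chi_1(N^jt)+o(1),\qquad\frac{t+V_{tt}}t=1+\sum_j(k_j-k_{j-1})\chi_2(N^jt). \]If $|t|\geq1/N$, both quantities equal $1$. Otherwise, let $j\leq J$ be the largest index such that $N^j|t|<1$; then both equal $k_{j-1}(1+O(a))+o(1)$. We can thus fix $a$, independently of $J$, so that for large $N$ the function $\beta$ is smooth on $\R^2$, takes values in $[1/2,2]$, and equals $1$ for $|t|\geq1/N$. By construction, $(\beta G)_{xx}+G_{tt}=0$ and $G_t(x,0)=k_J(x)+o(1)$.

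As $N\to\infty$, $\fint\sqrt{k_J}$ tends to $(\fint\sqrt{1+a\cos x})^J$, and $\fint\sqrt{1+a\cos x}<1$. So, given a small $\sigma>0$, we can choose $J$ and then $N$ such that $\fint\sqrt{k_J}\leq\sigma$. Take a smooth $2\pi$-periodic function $f$ with $\1_{\{k_J\geq2\}}\leq f\leq\1_{\{k_J>1\}}$. Then
\[ \fint\1_{\{f>0\}}\leq\sigma\qquad\text{and}\qquad\fint fk_J\geq1-\sqrt2\,\sigma. \]

Let $u$ be the bounded solution to $\beta u_{xx}+u_{tt}=0$ in $\R^2_+$ with datum $f$. It is periodic in $x$, smooth up to the boundary, and harmonic for $t>1/N$. In particular, $\fint u_t(x,1)=0$. Multiplying the equation by $G$ and integrating by parts on $[0,2\pi]\times[0,1]$, we get
\[ \fint u(x,1)=\fint f\,G_t(x,0)\geq\frac12. \]
By the Harnack inequality, $u(0,1)\geq c_0$ for an absolute constant $c_0>0$.

From now on, we regard $u$, $\beta$, and $f$ as functions on $\R^n_+$, $\R^n$, and $\R^d$ that do not depend on $x_2,\dots,x_d$. Then $L_\B u=0$ for $\B=\diag(\beta,1,\dots,1)$.

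\medskip

\noindent{\bf Step 2: Vertical layers.} Use Lemma \ref{cycle} in dimension $3$ with $Z=[-1,1]^3$. Turn each diagonal $3\times3$ matrix into an $n\times n$ one by repeating its last entry. Splittings remain splittings, with directions among $e_1,e_2,e_3$. Since $n\geq4$, these directions are horizontal, so the corresponding layers do not depend on $t$.

Apply the lemma $k$ times, starting from $z(X)=(\log\beta(X),0,0)$, and keep only the second matrix of each pair. This decomposes $\B(X)$ into finitely many smooth fields $\A_l(X)$. Each of them is either a constant matrix from a fixed finite set, or has the form $e^{\Phi_k\circ\dots\circ\Phi_1(z(X))}$. Thus they are $\Lambda$-elliptic for an absolute constant $\Lambda$, and
\[ |\partial_t\A_l|\lesssim(3/4)^k\|\partial_t\beta\|_\infty. \]
We fix $k$ so that $|\partial_t\A_l|\leq\delta$.

By \eqref{hR}, there is $R=R(n)>2\pi$ such that $h_R(0,1)\leq c_0/4$ for every operator with coefficients in $\E(\Lambda)$. Let $\eta>0$. Realize the splittings one after the other by Lemma \ref{layers}, on $U=B_R^+$ and starting from the function $u$. We obtain a partition of $\R^d$, up to a null set, into open sets $O_l$, and $\varphi\in C_0^\infty(U)$, such that
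\begin{equation}\label{res}
\|\varphi\|_\infty+\|\Res_\A(u+\varphi)\|_{L^n(U)}<\eta
\end{equation}
for $\A=\sum_l\1_{O_l}(x)\A_l(x,t)$. By \eqref{open}, the inequality \eqref{res} persists if we replace the functions $\1_{O_l}$ by their mollifications in $x$ at a small common scale. The new $\A$ is smooth on $\R^n$, is $\Lambda$-elliptic, and satisfies $|\partial_t\A|\leq\delta$.

\medskip

\noindent{\bf Step 3: Conclusion.} Let $\wt u$ be the solution to $L_\A\wt u=0$ in $U$ that equals $u$ on $\partial U$. By \eqref{res} and Lemma \ref{ABP} (i), $|\wt u-u|\lesssim R\eta$. So $\wt u(0,1)\geq c_0/2$ if $\eta$ is small enough. Set $Q_0=(-R,R)^d$ and $E=Q_0\cap\{f>0\}$. Since $0\leq u\leq1$, the maximum principle in $U$ gives
\[ \frac{c_0}2\leq\wt u(0,1)\leq\omega_\A^{(0,1)}(E)+h_R(0,1)\leq\omega_\A^{(0,1)}(E)+\frac{c_0}4. \]
By the Harnack inequality, $\omega_\A^{X_{Q_0}}(E)\geq c$ for some $c=c(n)>0$. Finally, $|E|\lesssim R^d\sigma$, which is at most $\delta$ if $\sigma$ was chosen small enough. \ep

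\end{document}
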